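\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\per}{\operatorname{per}}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}

\title{Spatial random permutations at all temperatures:\\ exponential decay or winding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider random permutations $\sigma$ of a periodic set of points in $\R^d$, with weight $\exp\{-\alpha\sum_x V(\sigma(x)-x)\}$. The choice $V(x)=\|x\|^2$ is Feynman's model of liquid helium. For $d\ge2$, finiteness of the cycles and uniqueness of the Gibbs measure have been obtained by perturbative methods, for large $\alpha$.

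\noindent We prove a dichotomy valid at every temperature. Either cycle lengths and correlations decay exponentially and there is a unique Gibbs measure on finite cycle permutations, or the winding number on arbitrarily large tori is non-zero with probability at least $1/(8(2^d-1))-o(1)$. This constant does not depend on the points, the potential or the temperature. Exponential decay therefore persists up to the onset of a superfluid response.

\noindent For the quadratic potential in the plane we deduce that the superfluid density is positive exactly when exponential decay fails. Its upper limit, in units of the temperature, is either $0$ or at least $1/12$, so it jumps at every transition point, as Nelson and Kosterlitz predicted for two-dimensional superfluids.
\end{abstract}

\section{Introduction}

In his theory of the $\lambda$ transition, Feynman \cite{Fey} replaced the Bose gas by a random permutation of a set $\Omega$ of atomic positions, with formal law
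\begin{equation}\label{formal}
\mu(\sigma)=\frac1Z\exp\Big\{-\alpha\sum_{x\in\Omega}V(\sigma(x)-x)\Big\},\qquad V(x)=\|x\|^2 .
\end{equation}
The parameter $\alpha$ is the temperature. He argued that the liquid becomes superfluid when long cycles appear. On $\Z^d$ with $d\ge3$, infinite cycles are expected below a critical value of $\alpha$ \cite{GRU}. On $\Z^2$, simulations of Betz \cite{Betz} indicate a Kosterlitz--Thouless transition, at which the tail of the cycle length changes from exponential to polynomial.

The case $d=1$ is well understood \cite{BR,DH}. In higher dimensions, Gandolfo, Ruiz and Ueltschi \cite{GRU} showed that cycles are finite for large $\alpha$. In the same regime, Armend\'ariz, Ferrari, Groisman and Leonardi \cite{AFGL} constructed the unique Gibbs measure on finite cycle permutations. Armend\'ariz, Ferrari and Frevenza \cite{AFF}, whose paper is our starting point, extended this to Poisson points of low density. Exponential tails for nearest neighbour jumps and large $\alpha$ appear in \cite{BT}. In the opposite regime, Taggi \cite{Taggi} and Klippel, Taggi and Wu \cite{KTW} proved long-range order for reflection positive weights. The latter paper also excludes long-range order when the normalized weight of a fixed point exceeds $1/2$. For infinite cycles in the related interchange process see \cite{Kli}. All the results for $d\ge2$ need an explicit condition on the weights, and they do not describe intermediate temperatures.

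Superfluidity is measured by the winding number $W$ of the permutation on a torus of side $L$. By the formula of Pollock and Ceperley \cite{PC}, the superfluid density is proportional to $L^{2-d}\,\E\|W\|^2$. Two questions arise. Can there be temperatures at which correlations decay slowly although there is no winding? Is the superfluid density in the plane discontinuous, as Nelson and Kosterlitz \cite{NK} predicted?

The closest results we know concern the planar XY model and its dual height function \cite{AHPS,vEL,Lam1,Lam2}. In particular, Lammers \cite{Lam1} proved that the height function is either localized or has logarithmic variance with a universal lower bound on the coefficient. These proofs use planarity and correlation inequalities of FKG or Ginibre type. Neither tool is available for \eqref{formal}, where jumps cross each other and no monotonicity is known.

We answer both questions for periodic sets of points. Our first result holds in every dimension and for general potentials. It says that the conclusions of the high temperature theory hold, with exponential bounds, as soon as the probability of winding stays below a universal constant. Our second result verifies these conclusions from the winding number of a single torus. The third concerns the quadratic potential in the plane. There the superfluid density is positive exactly when exponential decay fails, and it jumps at the boundary between the two regimes.

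Three things are not proved here. We do not show that the temperatures with exponential decay form an interval. We do not show that the winding regime is non-empty for the quadratic potential; for $V(x)=\|x\|_1$ and $d\ge3$ this follows from \cite{KTW}. Finally, the method needs periodicity and does not cover Poisson points, although the thresholds we find do not depend on the period.

The proofs use superpositions of two configurations, a classical device for matchings \cite{HL}. A permutation of a torus of double size projects to a pair of permutations of the original torus. This is the observation behind Csikv\'ari's inequality for $2$-lifts of bipartite graphs \cite{Csi}. We apply it to configurations with an open path, and find that the susceptibility can grow from one scale to the next only if closed loops wind around the torus. On the other hand, an inequality of Simon--Lieb type \cite{Sim,Lieb} forces the susceptibility to grow at least linearly unless correlations decay exponentially. Comparing the two growth rates gives the universal constant.

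Section~\ref{s:setting} contains the definitions and the statements. In \S\ref{s:super} we prove the inequalities obtained by superposition, and in \S\ref{s:winding} we deduce the existence of winding. Gibbs measures are treated in \S\ref{s:gibbs} and the planar case in \S\ref{s:plane}. The bound on cycle lengths is proved in the appendix.

\section{Setting and results}\label{s:setting}

Fix $d\ge2$, an integer $\rho\ge1$ and vectors $u_1,\dots,u_\rho\in[0,1)^d$, not necessarily distinct. The set of points and their positions are
\[
\Omega=\Z^d\times\{1,\dots,\rho\},\qquad X(x,i)=x+u_i .
\]
Thus $\rho$ is the density. After a change of scale, this covers the lattice with any periodic multiplicities. We write $|s-t|=\|X(s)-X(t)\|$. For an integer $r\ge0$, let $B_r$ be the set of points with position in $[-r,r+1)^d$.

The potential $V\colon\R^d\to[0,\infty)$ is even and satisfies $V(0)=0$ and $\liminf_{\|x\|\to\infty}V(x)/\|x\|>0$. For $\alpha>0$ put $w(s,t)=e^{-\alpha V(X(t)-X(s))}$. We fix $\kappa>0$ such that
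\begin{equation}\label{moment}
M:=\max_s\sum_{t\in\Omega}w(s,t)\,e^{\kappa|s-t|}<\infty .
\end{equation}
Constants $c,C>0$ may depend on $\Omega$, $V$ and $\alpha$, and may change from line to line.

For a finite $U\subset\Omega$, let $\mu_U$ be the law on permutations of $U$ proportional to $\prod_{s\in U}w(s,\sigma(s))$, extended by the identity outside $U$. We use the specifications of \cite{AFF}. Given a permutation $\xi$ of $\Omega$ and a finite set $\Lambda$, let $U(\xi,\Lambda)$ be the union of the cycles of $\xi$ contained in $\Lambda$. The measure $\mu_\Lambda^\xi$ samples $\sigma$ on this set according to $\mu_{U(\xi,\Lambda)}$ and puts $\sigma=\xi$ elsewhere. A probability $\mu$ on permutations is a \emph{Gibbs measure} if $\mu=\int\mu^\xi_\Lambda\,d\mu(\xi)$ for every finite $\Lambda$. Weak limits refer to the product topology of $\Omega^\Omega$.

Next let $\Gamma=L_1\Z\times\dots\times L_d\Z$. The periodic measure $\mu_\Gamma$ is the law on permutations of $\Omega$ commuting with $\Gamma$ that is proportional to $\prod_{s\in\Omega/\Gamma}w(s,\sigma(s))$. The total displacement of such a permutation is
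\[
D(\sigma)=\sum_{s\in\Omega/\Gamma}\big(X(\sigma(s))-X(s)\big)\in\Gamma .
\]
For $\Gamma=L\Z^d$ we write $\mu_L$ and $\E_L$, and define the \emph{winding number} $W=D/L\in\Z^d$. If $W\ne0$, then $\sigma$ has infinite cycles in $\Omega$. We denote by $\ell_L(s)$ the length of the cycle of $s$ for the permutation induced on $\Omega/L\Z^d$, and by $d_L$ the distance between positions on the torus.

The \emph{two-point function} $G_U(s,t)$ is the total weight of the bijections $U\setminus\{s\}\to U\setminus\{t\}$, divided by the total weight of the permutations of $U$. The functions $G_\Gamma$ and $G_L$ are defined in the same way on $\Omega/\Gamma$, with weights $\sum_{g\in\Gamma}w(s,t+g)$. The \emph{susceptibility} is
\[
\chi=\max_{s\in B_0}\sum_tG(s,t),
\]
where $t$ runs over $U$ or $\Omega/\Gamma$. It carries the same subscript as $G$.

\paragraph{The general potential case.}

\begin{teo}\label{t:main}
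For every $\alpha>0$, exactly one of the following holds.
\begin{enumerate}
\item[\rm(A)] There are $c,C>0$ such that, for all $L,n\ge1$ and all points $s,t$,
\begin{gather}
G_L(s,t)\le Ce^{-c\,d_L(s,t)},\label{decay}\\
\mu_L(\ell_L(s)>n)\le Ce^{-cn},\qquad \mu_L(W\ne0)\le Ce^{-cL}.\label{tails}
\end{gather}
There is a unique Gibbs measure concentrated on finite cycle permutations. It is the weak limit of $\mu_U$ as $U\uparrow\Omega$ and of $\mu_L$ as $L\to\infty$, and its cycle lengths have exponential tails.
\item[\rm(B)] For every $L\ge1$,
\begin{equation}\label{universal}
\limsup_{j\to\infty}\ \mu_{2^jL}(W\ne0)\ \ge\ \frac1{8(2^d-1)} .
\end{equation}
Moreover, there is $c>0$ such that $\chi_L\ge cL$ for all $L$, $\chi_U\ge cR$ whenever $U\supset B_R$, and
\begin{equation}\label{heavy}
\limsup_{L\to\infty}\ L^{d-1}\max_s\mu_L(\ell_L(s)>cL)>0 .
\end{equation}
\end{enumerate}
The set of $\alpha$ for which {\rm(A)} holds is open. If $V(x)>0$ for $x\ne0$, it contains all large $\alpha$.
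\end{teo}

In particular, each of the following conditions is equivalent to (A): the probability of winding tends to zero; the susceptibilities $\chi_L$ are bounded; for some $p>d-1$, the moments $\E_L[\ell_L(s)^p]$ are bounded. Alternative (A) can also be verified on one torus.

\begin{teo}\label{t:one}
There are $K,\varepsilon>0$, depending only on $d$, such that {\rm(A)} holds whenever
\[
\sum_{i=1}^d\E_L\big[\cosh(KW_i)-1\big]\le\varepsilon\qquad\text{for some }L\ge1 .
\]
\end{teo}

\paragraph{The quadratic potential case in the plane.} For $d=2$, the superfluid density in units of the temperature is
\[
\Upsilon_L=\tfrac12\,\E_L\|W\|^2 .
\]

\begin{teo}\label{t:plane}
Let $d=2$ and $V(x)=\|x\|^2$. Then $\Upsilon_L\le\rho/(2\alpha)$ for all $L$. In case {\rm(A)} we have $\Upsilon_L\le Ce^{-cL}$. In case {\rm(B)} we have
\[
\limsup_{L\to\infty}\Upsilon_L\ge\frac1{12},\qquad\quad 2\Upsilon_L\ge\mu_L(W\ne0)\ge c_*e^{-C_*\rho/\alpha}\quad\text{for every }L,
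\]
where $c_*,C_*>0$ are absolute constants, and $\max_s\mu_L(\ell_L(s)>cL)\ge c/L$ for all large $L$.
\end{theorem_placeholder}
\end{teo}

Since (A) is an open condition, (B) holds at every transition point. Hence both the upper and the lower limit of $\Upsilon_L$ are discontinuous there. The constant $1/12$ is not expected to be optimal: the prediction of \cite{NK} is close to $2/\pi$. The theorem also shows that (A) holds whenever $\alpha>6\rho$. This condition involves only the mean density, however strongly the points cluster.

\section{Superposition of two configurations}\label{s:super}

A \emph{system} is either a finite set $U\subset\Omega$ or a torus $\Omega/\Gamma$. Its \emph{jumps} are the pairs $(s,t)\in U^2$ in the first case, and the $\Gamma$-orbits of pairs $(s,t)\in\Omega^2$ in the second. A jump has a tail $s$, a head $t$, a weight $w(s,t)$, a displacement $X(t)-X(s)$ and a length $|s-t|$. On a torus, two points are joined by infinitely many jumps, with different displacements.

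For each point $s$ of the system draw two vertices $s^-$ and $s^+$, and draw each jump as an edge from $s^-$ to $t^+$. Let $S,T$ be sets of points of equal size. A \emph{configuration with holes} $(S,T)$ is a set of edges that leaves the vertices $s^-$, $s\in S$, and $t^+$, $t\in T$, uncovered, and covers every other vertex exactly once. Its weight is the product of the weights of its edges, and $Z(S,T)$ denotes the sum of these weights. Configurations without holes are the permutations of \S\ref{s:setting}. Their total weight is $Z$, and $G(s,t)=Z(s,t)/Z$.

Reversing all jumps shows that $Z(S,T)=Z(T,S)$ and that $D$ has a symmetric law. Adding fixed points, which have weight one, shows that
\begin{equation}\label{fixed}
Z(S\cup F,T\cup F)\le Z(S,T)\qquad\text{if }F\cap(S\cup T)=\emptyset .
\end{equation}

The superposition of two configurations consists of doubled edges, alternating loops, and alternating paths that end at holes. To \emph{switch} a loop or a path is to exchange its edges between the two configurations. This preserves the product of their weights.

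\begin{lema}\label{l:basic}
In every system, $G(s,t)\le\sqrt2$ and $Z(S,T)\le Z\per\big(G(s,t)\big)_{s\in S,\,t\in T}$.
\end{lema}

\begin{proof}
By \eqref{fixed}, $G(s,s)\le1$. For $s\ne t$, superpose configurations with holes $(s,t)$ and $(t,s)$. The path starting at $s^-$ ends at $t^+$ or at $t^-$. Switching it is injective, and so
\[
Z(s,t)^2\le Z\,Z(\{s,t\},\{s,t\})+Z(t,t)\,Z(s,s)\le2Z^2 .
\]
Now superpose a configuration with holes $(S,T)$ and one without holes, and fix $s\in S$. The path starting at $s^-$ ends at $t^+$ for some $t\in T$. Switching it gives
\[
Z(S,T)\,Z\le\sum_{t\in T}Z(S\setminus\{s\},T\setminus\{t\})\,Z(s,t).
\]
The second claim follows by induction on $|S|$.
\end{proof}

\begin{lema}\label{l:jumps}
There is a constant $K_0$ such that, for all $L,n,s$, the $\mu_L$-probability that the first $\min(n,\ell_L(s))$ jumps of the cycle of $s$ have total length at least $K_0n$ is at most $e^{-n}$. For $L\ge K_0$ and $n=\lfloor L/K_0\rfloor$,
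\begin{equation}\label{windlength}
\mu_L(W\ne0)\le\rho L^d\Big(e^{-n}+\frac1n\max_s\mu_L(\ell_L(s)>n)\Big).
\end{equation}
\end{lema}

\begin{proof}
Fix $m\le n$ consecutive jumps through $s=s_0,s_1,\dots,s_m$. These points are distinct on the torus, except that possibly $s_m=s_0$. By \eqref{fixed}, the probability that all these jumps are used is at most their weight times $G_L(s_0,s_m)\le\sqrt2$. By \eqref{moment}, the probability in the statement is at most $\sqrt2\,nM^ne^{-\kappa K_0n}$. Take $\kappa K_0=\log M+2$.

If $W\ne0$, some cycle on the torus has non-zero displacement, and hence total length at least $L\ge K_0n$. The probability that such a cycle has at most $n$ points is at most $\rho L^de^{-n}$. Otherwise more than $n$ points satisfy $\ell_L(s)>n$, and Markov's inequality gives \eqref{windlength}.
\end{proof}

\paragraph{Comparison inside a finite set.}

\begin{df}
A system \emph{contains} a finite set $B\subset\Omega$ if $B\subset U$, or if $B$ injects into $\Omega/\Gamma$. In that case the jumps represented by pairs in $B^2$ are called \emph{inner}, and all others \emph{outer}. We write $\partial B$ for the set of pairs $(u,y)\in\Omega^2$ with exactly one entry in $B$.
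\end{df}

Every outer jump with its tail in $B$ is represented by a unique $(u,y)\in\partial B$ with $u\in B$, and similarly for heads. We extend $G$ to $\Omega^2$ periodically on a torus, and by zero in the case of a finite set.

Let $\cS$ and $\cS'$ be two systems containing $B$, and mark the quantities of $\cS'$ with a prime. Take $s\in B$, a configuration $\omega$ of $\cS$ with holes $(s,t)$, and a configuration $\omega'$ of $\cS'$ without holes. Starting at $s^-$, follow alternately the edges of $\omega'$ and of $\omega$. Stop on reaching $t^+$, or when the next edge is outer. In the second case we say that the pair \emph{escapes}.

\begin{lema}\label{l:simon}
The total weight of the escaping pairs is at most
\[
ZZ'\sum_{(u,y)\in\partial B}w(u,y)\,G'(s,y)\,G(u,t).
\]
Consequently
\begin{equation}\label{simon}
G(s,t)\le\sqrt2\,\one\{t\in B\}+\sum_{(u,y)\in\partial B}w(u,y)\,G'(s,y)\,G(u,t),
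\end{equation}
where the indicator refers to the image of $B$ in $\cS$.
\end{lema}

\begin{proof}
The walk is self-avoiding, because the degrees are at most two and $\omega$ does not cover $s^-$. It uses only inner edges, which belong to both systems, so it can be switched.

An escaping walk stops in one of two ways. It may stop at a vertex $u^-$, $u\in B$, whose edge $(u,y)$ in $\omega'$ is outer. Or it may stop at a vertex $y^+$, $y\in B$, whose edge $(u,y)$ in $\omega$ is outer. In either case, switch the walk and delete this outer edge. The new configuration of $\cS$ has holes $(u,t)$, and the new configuration of $\cS'$ has holes $(s,y)$. Given $(u,y)$, the walk is recovered as the alternating path of inner edges starting at $s^-$. So the map is injective, and the first claim follows.

If the pair does not escape, then $t\in B$. Switching the walk moves both holes to $\cS'$, so these pairs weigh at most $ZZ'G'(s,t)\le\sqrt2\,ZZ'$.
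\end{proof}

Put
\[
\varphi(s,B,\cS')=\sum_{(u,y)\in\partial B}w(u,y)\,G'(s,y),\qquad C_0=2\max_y\sum_uw(u,y)\,(1+|u-y|).
\]

\begin{lema}\label{l:criterion}
Suppose that for each $s\in B_0$ there are a finite set $B\ni s$ and a system $\cS'$ containing $B$ with $\varphi(s,B,\cS')<1$. Then \eqref{decay} holds. This is the case if some system containing $B_R$ has $\chi<(R+1)/C_0$.
\end{lema}

\begin{proof}
By dominated convergence there are $c\in(0,\kappa]$ and $\theta<1$ such that, for each $s\in B_0$,
\[
\sum_{(u,y)\in\partial B}w(u,y)\,G'(s,y)\,e^{c|u-s|}\le\theta .
\]
Let $L$ be so large that the torus of side $L$ contains all these sets $B$. Put $m_L=\max_{s,t}e^{c\,d_L(s,t)}G_L(s,t)$. By translation invariance the maximum is attained with $s\in B_0$. So \eqref{simon} gives $m_L\le C+\theta m_L$, with $C$ independent of $L$. The remaining values of $L$ are covered by Lemma~\ref{l:basic}.

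For the last claim, note that a pair $(u,y)$ belongs to $\partial B_r$ for at most $1+|u-y|$ values of $r$. Also, each jump of the system has at most two representatives with an entry in $B_R$. Therefore $\sum_{r=0}^R\varphi(s,B_r,\cS')\le C_0\chi<R+1$, and one of the terms is less than one.
\end{proof}

\paragraph{Doubling the torus.} Let $\Gamma'\subset\Gamma$ be obtained by doubling one side of $\Gamma$. Let $\omega,\omega'$ be independent with law $\mu_\Gamma$. Traverse a loop of their superposition, and add the displacements of its jumps, with sign $+$ or $-$ according to the direction of traversal. The result is a vector $\delta\in\Gamma$, defined up to sign. Call the loop \emph{even} if $\delta\in\Gamma'$ and \emph{odd} otherwise. Let $\mathcal E$ be the event that all loops are even, and let $P$ be its probability. We have $P>0$, since both permutations may be the identity.

\begin{lema}\label{l:double}
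The law of $D$ under $\mu_{\Gamma'}$ is the law of $D(\omega)+D(\omega')$ conditioned on $\mathcal E$. Moreover,
\begin{equation}\label{growth}
\chi_{\Gamma'}\le\chi_\Gamma/P .
\end{equation}
\end{lema}

\begin{proof}
Each vertex and each edge of $\Omega/\Gamma$ has two lifts to $\Omega/\Gamma'$. A configuration of $\Omega/\Gamma'$ without holes projects to a multiset $\cH$ of edges that covers every vertex twice. So $\cH$ consists of doubled edges and loops. Its weight, counted with multiplicity, equals the weight of the configuration.

We count the configurations that project to a given $\cH$, one component at a time.
\begin{itemize}
\item For a doubled edge both lifts are used, so there is one choice.
\item The preimage of an even loop consists of two disjoint copies of it. We must take one alternating class of edges in the first copy and the other class in the second. There are two choices.
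\item The preimage of an odd loop is a single loop of twice the length. Each of its two perfect matchings contains both lifts of half of the edges, and no lift of the others. So there is no admissible choice.
\end{itemize}
On the other hand, to write $\cH$ as the superposition of an ordered pair $(\omega,\omega')$ there is one choice for each doubled edge and two for each loop. The two counts agree when all loops are even. Thus
\begin{equation}\label{cover}
Z_{\Gamma'}=Z_\Gamma^2\,P,
\end{equation}
and under $\mu_{\Gamma'}$ the projection has the law of the superposition conditioned on $\mathcal E$. The total displacement is a function of $\cH$, and the first claim follows.

Now fix points $s,t$ of $\Omega/\Gamma$ and a lift $\tilde s$ of $s$. Consider the configurations of $\Omega/\Gamma'$ with holes $(\tilde s,\tilde t)$, where $\tilde t$ is either lift of $t$. Their projection consists of doubled edges, loops, and one path from $s^-$ to $t^+$.

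The preimage of this path consists of two disjoint copies. In the copy that starts at $\tilde s^-$ we must take the second, fourth, \dots\ edges, and in the other copy the first, third, \dots\ edges. This also determines $\tilde t$. So the path has exactly one lift. There is also exactly one way to divide it between a configuration of $\Omega/\Gamma$ with holes $(s,t)$ and a configuration without holes. The other components are counted as before. Forgetting that the loops must be even, we get
\[
\sum_{\tilde t}Z_{\Gamma'}(\tilde s,\tilde t)\le Z_\Gamma(s,t)\,Z_\Gamma .
\]
Divide by \eqref{cover} and sum over $t$ to obtain \eqref{growth}.
\end{proof}

\begin{lema}\label{l:odd}
We have $P\ge1-4\mu_\Gamma(D\ne0)$. If the doubled side is the $i$-th one, then also $P\ge1-2\,\E_\Gamma[(D_i/L_i)^2]$.
\end{lema}

\begin{proof}
Given the superposition $\cH$, the two ways of dividing each loop between $\omega$ and $\omega'$ are equally likely, independently for different loops. So $D(\omega)-D(\omega')$ is the sum of the vectors $\delta$ of the loops, with independent uniform signs.

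If an odd loop exists, this sum is non-zero with conditional probability at least $1/2$. Hence $1-P$ is at most twice the probability that $D(\omega)\ne D(\omega')$, and the latter is at most $2\mu_\Gamma(D\ne0)$.

Similarly, the conditional second moment of $(D_i(\omega)-D_i(\omega'))/L_i$ is $\sum(\delta_i/L_i)^2$. This is at least one if an odd loop exists. Its expectation is $2\,\E_\Gamma[(D_i/L_i)^2]$, because $D$ has mean zero.
\end{proof}

\section{Existence of winding}\label{s:winding}

In this section we show that (B) holds whenever \eqref{decay} fails. Fix $L$ and pass from $\Gamma_0=L\Z^d$ to $\Gamma_d=2L\Z^d$ by doubling one side at a time. Let $P_j$ be the probability $P$ for the step from $\Gamma_{j-1}$ to $\Gamma_j$. Put $Q_0=1$ and $Q_j=P_1\cdots P_j$. By \eqref{growth},
\begin{equation}\label{step}
\chi_{2L}\le\chi_L/Q_d .
\end{equation}

\begin{lema}\label{l:Q}
$Q_d\ge1-4(2^d-1)\,\mu_L(W\ne0)$.
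\end{lema}

\begin{proof}
Let $p_j=\mu_{\Gamma_j}(D\ne0)$. Lemma~\ref{l:double} gives $p_j\le2p_{j-1}/P_j$, so that $Q_jp_j\le2^jp_0$. By Lemma~\ref{l:odd},
\[
Q_j\ge Q_{j-1}(1-4p_{j-1})\ge Q_{j-1}-2^{j+1}p_0 .
\]
Sum over $j=1,\dots,d$.
\end{proof}

\begin{lema}\label{l:B}
If \eqref{decay} fails, then {\rm(B)} holds.
\end{lema}

\begin{proof}
The torus of side $L$ contains $B_R$ with $R=\lfloor(L-1)/2\rfloor$. So Lemma~\ref{l:criterion} gives
\begin{equation}\label{linear}
\chi_L\ge\frac L{2C_0}\quad\text{for all }L,\qquad\qquad\chi_U\ge\frac{R+1}{C_0}\quad\text{for }U\supset B_R .
\end{equation}
Suppose that \eqref{universal} fails for some $L$. By Lemma~\ref{l:Q} there is $q>1/2$ such that $Q_d\ge q$ at the scale $2^jL$, for all large $j$. Then \eqref{step} gives $\chi_{2^jL}\le Cq^{-j}=o(2^j)$, which contradicts \eqref{linear}. Finally, \eqref{heavy} follows from \eqref{universal} and \eqref{windlength}.
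\end{proof}

The threshold in Theorem~\ref{t:one} comes from the next lemma. For $K\ge2$, put
\[
v_L=\sum_{i=1}^d\E_L[\cosh(KW_i)-1],
\]
and note that $\mu_L(W\ne0)\le v_L$.

\begin{lema}\label{l:contract}
There are $K\ge2$ and $\varepsilon>0$, depending only on $d$, such that $v_L\le\varepsilon$ implies $v_{2L}\le v_L/2$.
\end{lema}

\begin{proof}
For $a\in\R^d$, Lemma~\ref{l:double} gives $\E_{\Gamma_j}e^{a\cdot D}\le(\E_{\Gamma_{j-1}}e^{a\cdot D})^2/P_j$. Hence
\[
\E_{2L}\,e^{a\cdot D}\le\big(\E_L\,e^{a\cdot D}/Q_d\big)^{2^d}.
\]
Take $a$ equal to $K/L$ times the $i$-th unit vector. Then $a\cdot D=KW_i$ on the small torus and $a\cdot D=2KW_i$ on the large one. By the symmetry of $W$ and Lemma~\ref{l:Q}, for $v_L\le\varepsilon$ we get
\[
\E_{2L}\cosh(2KW_i)\le\Big(\frac{1+v_L}{1-4(2^d-1)v_L}\Big)^{2^d}\le1+C_1v_L ,
\]
where $\varepsilon$ and $C_1$ depend only on $d$, and not on $K$. For every integer $n$,
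\[
\cosh(2Kn)-1=2\,(\cosh Kn+1)(\cosh Kn-1)\ge2\cosh K\,(\cosh Kn-1).
\]
Thus $v_{2L}\le dC_1v_L/(2\cosh K)$. It suffices to choose $K\ge2$ with $\cosh K\ge dC_1$.
\end{proof}

\section{Existence and uniqueness of Gibbs measures}\label{s:gibbs}

We now assume \eqref{decay} and prove the rest of (A). The first bound in \eqref{tails} is proved in the appendix. The second follows from the first and \eqref{windlength}.

\begin{lema}\label{l:local}
Assume \eqref{decay} and let $F\subset\Omega$ be finite. For large $R$ and every system $\cS$ containing $B_R$, the laws of $\sigma|_F$ in $\cS$ and under $\mu_{10R}$ differ in total variation by at most $C_Fe^{-cR}$.
\end{lema}

\begin{proof}
Let $\cS'$ be the torus of side $10R$ and put $B=B_R$. Sample independent configurations $\omega,\omega'$ of $\cS$ and $\cS'$, without holes. Call $s\in F$ \emph{good} if $s^-$ lies on a doubled edge or an alternating loop made of inner edges. Consider the event that all points of $F$ are good. On it, switching these loops is a weight-preserving involution that exchanges the two restrictions to $F$. So the distance is at most the probability that some $s\in F$ is not good.

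If $s$ is not good, there are two possibilities. Either its jump in $\omega$ is outer, or this jump is an inner jump $(s,t)$ and the pair obtained by deleting it from $\omega$ escapes. By Lemmas~\ref{l:basic} and~\ref{l:simon}, the probability is at most
\[
\sqrt2\sum_{t\notin B}w(s,t)+\sqrt2\,M\,\varphi(s,B,\cS').
\]
The first term is exponentially small in $R$ by \eqref{moment}. So is the contribution to $\varphi$ of the pairs with $|u-y|>R/2$. For the other pairs, $d_{10R}(s,y)\ge R/2-C_F$, and \eqref{decay} applies.
\end{proof}

\begin{lema}\label{l:A}
If \eqref{decay} holds, then {\rm(A)} holds.
\end{lema}

\begin{proof}
By Lemma~\ref{l:local}, for every finite $F$ the laws of $\sigma|_F$ under $\mu_U$, $U\uparrow\Omega$, and under $\mu_L$, $L\to\infty$, converge in total variation to a common limit. These limits define a probability $\mu$ on $\Omega^\Omega$.

Fix $s$ and $n$. Under $\mu_L$, if $\ell_L(s)\le n$ and the cycle of $s$ has total length less than $L$, then $\sigma^j(s)=s$ for some $1\le j\le n$. The last event is both open and closed. So \eqref{tails} and Lemma~\ref{l:jumps} show that its $\mu$-probability is at least $1-Ce^{-cn}$. In particular every point is $\mu$-almost surely periodic. Hence $\mu$ is concentrated on finite cycle permutations, and cycle lengths have exponential tails.

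Let $f$ be a bounded function of $\sigma|_F$. For $U\supset\Lambda$ we have $\mu_U(f)=\int\mu_\Lambda^\xi(f)\,d\mu_U(\xi)$. The integrand depends only on the restriction of $\xi$ to $\Lambda\cup F$. Letting $U\uparrow\Omega$ shows that $\mu$ is a Gibbs measure.

Let $\nu$ be any Gibbs measure concentrated on finite cycle permutations. For $\nu$-almost every $\xi$, the sets $U(\xi,B_r)$ increase to $\Omega$ as $r\to\infty$, and so $\mu^\xi_{B_r}(f)\to\mu(f)$. By dominated convergence, $\nu(f)=\int\mu^\xi_{B_r}(f)\,d\nu(\xi)\to\mu(f)$. Hence $\nu=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The two alternatives exclude each other, and by Lemmas~\ref{l:B} and~\ref{l:A} one of them holds.

If (A) holds, then $\sup_L\chi_L<\infty$, so $\chi_L<L/(2C_0)$ for some $L$. Both sides are continuous in $\alpha$. By Lemma~\ref{l:criterion}, (A) holds in a neighbourhood of $\alpha$.

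Finally, suppose that $V$ is positive away from the origin. Given $s\in B_0$, take both $B$ and $\cS'$ to be the set of points with position $X(s)$. Then $\varphi(s,B,\cS')\le\sqrt2\sum_{y\in B,\,u\notin B}w(u,y)$, which tends to zero as $\alpha\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:one}]
If $v_L\le\varepsilon$, Lemma~\ref{l:contract} gives $\mu_{2^jL}(W\ne0)\le2^{-j}\varepsilon$ for all $j$. This excludes \eqref{universal}.
\end{proof}

\section{The quadratic potential in the plane}\label{s:plane}

Let $d=2$ and $V(x)=\|x\|^2$. The next lemma is an exponential form of the familiar bound of the superfluid density by the total density; compare \cite{Leg}.

\begin{lema}\label{l:gauss}
For all $L\ge1$, $\lambda\in\R$ and $i=1,2$, we have $\E_L\,e^{\lambda W_i}\le e^{\rho\lambda^2/(4\alpha)}$.
\end{lema}

\begin{proof}
Put $k(x)=\sum_{g\in L\Z^2}e^{-\alpha\|x+g\|^2}$. For $a\in\R^2$ and $b=a/(2\alpha)$, completing the square in each of the $\rho L^2$ jumps gives
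\[
Z\;\E_L\,e^{a\cdot D}=e^{\rho L^2\|a\|^2/(4\alpha)}\,\per\big(k(X(t)-X(s)-b)\big)_{s,t\in\Omega/L\Z^2}.
\]
The Fourier coefficients of $k$ are positive, so $k(y-x)=\langle\psi_x,\psi_y\rangle$ for vectors $\psi_x$ in a Hilbert space. The Cauchy--Schwarz inequality for symmetrized tensor products \cite{MN} states that
\[
|\per(\langle f_m,h_n\rangle)|^2\le\per(\langle f_m,f_n\rangle)\,\per(\langle h_m,h_n\rangle).
\]
Apply it to the families $\psi_{X(s)+b}$ and $\psi_{X(t)}$. Both permanents on the right equal $Z$. It remains to take $a$ equal to $\lambda/L$ times the $i$-th unit vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
Expanding Lemma~\ref{l:gauss} at $\lambda=0$ gives $\Upsilon_L\le\rho/(2\alpha)$. The lemma also bounds $\E_L\|W\|^4$ uniformly in $L$. In case (A), the Cauchy--Schwarz inequality and \eqref{tails} then give $\Upsilon_L\le Ce^{-cL}$.

Assume (B), and double first the side $1$ and then the side $2$. Lemma~\ref{l:odd} gives $P_1\ge1-2\,\E_LW_1^2$. By Lemma~\ref{l:double}, the second moment of $D_2/L$ on the intermediate torus is at most $2\,\E_LW_2^2/P_1$. Applying Lemma~\ref{l:odd} again,
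\[
Q_2=P_1P_2\ge1-2\,\E_LW_1^2-4\,\E_LW_2^2 .
\]
We may also double the sides in the opposite order. The average of the two lower bounds is $1-6\Upsilon_L$, so \eqref{step} gives
\[
(1-6\Upsilon_L)\,\chi_{2L}\le\chi_L .
\]
If $\limsup_L\Upsilon_L<1/12$, then $\chi_{2^j}=o(2^j)$, which contradicts \eqref{linear}.

Next, Theorem~\ref{t:one} shows that $v_L>\varepsilon$ for every $L$. Using $\cosh^2x\le\cosh2x$, the Cauchy--Schwarz inequality and Lemma~\ref{l:gauss},
\[
\varepsilon<\sum_{i=1}^2\E_L\big[\one\{W\ne0\}\cosh(KW_i)\big]\le2\,\mu_L(W\ne0)^{1/2}\,e^{\rho K^2/(2\alpha)} .
\]
This is the stated bound, with $c_*=\varepsilon^2/4$ and $C_*=K^2$. The lower bound on the tail of $\ell_L$ now follows from \eqref{windlength}.
\end{proof}

\section*{Appendix}

We prove that \eqref{decay} implies $\mu_L(\ell_L(s)>n)\le Ce^{-cn}$. We may assume that the constant $c$ in \eqref{decay} is at most $\kappa/2$. Let $R\ge1$ be fixed later. Below, the constants $C$ do not depend on $R$, $L$, $k$ or $n$.

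\paragraph{A cycle through separated points.} Let $k\ge2$ be even, and let $x_1,\dots,x_k$ be points of the torus at mutual distances at least $R$. We claim that
\begin{equation}\label{marked}\tag{A.1}
\mu_L\big(x_1,\dots,x_k\text{ lie on one cycle, in this cyclic order}\big)\le\big(Ce^{-cR/2}\big)^k .
\end{equation}
Let $e_j$ be the jump out of $x_j$, with head $z_j$, weight $w(e_j)$ and length $|e_j|$. Deleting $e_1,\dots,e_k$ cuts the cycle into arcs from $z_j$ to $x_{j+1}$, with indices modulo $k$. An arc may consist of a single point. Reverse the arcs with odd $j$. The result is a configuration with holes
\[
S=\{x_j,z_j\colon j\text{ odd}\},\qquad T=\{x_j,z_j\colon j\text{ even}\},
\]
and each of these sets has $k$ elements. Reversal preserves the weight. It is injective for fixed $e_1,\dots,e_k$, since the reversed arcs are those that end at the points $z_j$ with $j$ odd. By Lemma~\ref{l:basic}, the probability in \eqref{marked} is at most
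\[
\sum_{e_1,\dots,e_k}\ \prod_{j=1}^kw(e_j)\ \per\big(G_L(a,b)\big)_{a\in S,\,b\in T}.
\]
For $a\in\{x_i,z_i\}$ and $b\in\{x_j,z_j\}$, the bound \eqref{decay} gives
\[
G_L(a,b)\le C\,e^{c|e_i|+c|e_j|}\,e^{-c\,d_L(x_i,x_j)} .
\]
Each index labels two rows or two columns. The permanent of a non-negative matrix is at most the product of its row sums, and $\sum_{j\ne i}e^{-c\,d_L(x_i,x_j)}\le Ce^{-cR/2}$. So the permanent is at most $(Ce^{-cR/2})^k\prod_je^{2c|e_j|}$. Summing over the jumps with \eqref{moment} proves \eqref{marked}.

\paragraph{Counting the marked points.} Let $N\le CR^d$ be the largest number of points of $\Omega$ at distance less than $R$ from a given point. For $n\ge2N$, let $k$ be the largest even integer not exceeding $n/N$. Then $n/N\le2k$.

Suppose that $\ell_L(s)>n$ and that the first $n$ jumps from $s$ have total length less than $K_0n$. Go through the points $s,\sigma(s),\dots,\sigma^{n-1}(s)$ in order. Mark a point if its distance on the torus from all previously marked points is at least $R$. At least $k$ points are marked. The first $k$ of them, $x_1=s,x_2,\dots,x_k\in\Omega$, satisfy $\sum_{j<k}|x_{j+1}-x_j|\le K_0n$. The number of sequences with this property is at most
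\[
e^{K_0n/N}\Big(\max_u\sum_{t\in\Omega}e^{-|u-t|/N}\Big)^k\le\big(e^{2K_0}\,CN^d\big)^k .
\]
Together with Lemma~\ref{l:jumps} and \eqref{marked}, this gives
\[
\mu_L(\ell_L(s)>n)\le e^{-n}+\big(CR^{d^2}e^{-cR/2}\big)^k .
\]
Choose $R$ so that the last bracket is at most $1/2$. Since $k\ge n/(2N)$, the bound follows.

\end{document}
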